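# Typical area-preserving surface flows have minimal self-joinings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the self-joinings of almost every smooth area-preserving flow with non-degenerate fixed points, on a closed surface of any genus. On each minimal component containing a saddle, the flow has minimal self-joinings of all orders. Moreover, any two of its rescalings by real factors of different absolute value are disjoint. The same holds for von Neumann flows over almost every interval exchange. One argument covers both the mixing and the non-mixing cases.

## 1. Introduction

Let $(\phi_t)$ be an ergodic flow on a probability space $(X,\mu)$, and let $\Delta_t$ be the law of $(p,\phi_tp)$. The flow has *2-fold minimal self-joinings* if every ergodic self-joining is $\mu\otimes\mu$ or some $\Delta_t$. It has *minimal self-joinings* (MSJ) if, for every $k$, every ergodic $k$-fold self-joining is a product of laws of tuples $(\phi_{t_1}p,\dots,\phi_{t_j}p)$.

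### Results

Let $\mathcal S$ be a closed oriented surface with a smooth area form $\omega$. A smooth closed 1-form $\eta$ defines an area-preserving, or *locally Hamiltonian*, flow whose vector field $\mathcal V$ satisfies $i_{\mathcal V}\omega=\eta$. We assume that the zeros of $\eta$ are non-degenerate. As usual, *almost every* means that the class of $\eta$ in $H^1(\mathcal S,\{\eta=0\};\mathbb R)$ lies outside a fixed Lebesgue null set.

**Theorem A.** *For almost every locally Hamiltonian flow on a surface of any genus, the restriction $(\phi_t)$ to any minimal component containing a saddle has the following properties.*

1. *It is weakly mixing and has MSJ.*
2. *The flows $(\phi_{at})$ and $(\phi_{bt})$ are disjoint for all nonzero real $a,b$ with $|a|\ne|b|$.*

The saddle assumption only excludes flows without fixed points on the torus.

Theorem A follows from a theorem on special flows. Let $T$ be an interval exchange transformation (IET) of $[0,1)$ with $d\ge2$ intervals. Let $\Sigma_0$ be the set of the $d-1$ interior endpoints, and put $\Sigma=\Sigma_0\cup\{0,1\}$. Write $r(x)=\operatorname{dist}(x,\Sigma)$. Let $r_0(x)$ be the distance from $x$ to the nearest point of $\Sigma_0$ on its left, or $\infty$ if there is none.

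We consider roof functions $f\in C^2([0,1]\setminus\Sigma)$ with $\inf f>0$, of either of two types.

* **(L)** *Logarithmic:* $c\,r_0^{-2}-C\le f''\le C r^{-2}$ for some $c,C>0$. No symmetry or asymmetry of the singularities is assumed.
* **(N)** *Von Neumann:* $f''$ is bounded and $\int f'\neq0$.

**Theorem B.** *For every irreducible permutation, almost every IET $T$ with that permutation, and every $f$ of type (L) or (N), the special flow over $T$ under $f$ has properties 1 and 2.*

**Corollary C.** *These flows have no nontrivial factors, their centralizer is $\{\phi_t:t\in\mathbb R\}$, and they are mildly mixing. Any two of them are isomorphic or disjoint.*

### Previous results

Ratner [Ra] classified the joinings of horocycle flows using a property of slow divergence of nearby orbits. Versions of her property were later proved for several classes of surface flows:

* von Neumann flows over rotations of bounded type, by Frączek–Lemańczyk [FL1] and Kanigowski [Ka];
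* typical flows with asymmetric logarithmic singularities, by Fayad–Kanigowski [FK] and Kanigowski–Kułaga-Przymus–Ulcigrai [KKU];
* flows with symmetric singularities over IETs of bounded type, by Kanigowski–Kułaga-Przymus [KK], who also proved mild mixing for this null set of IETs.

Ratner's property shows that non-product ergodic joinings have finite fibres, but it does not identify them.

Frączek and Lemańczyk [FL2] proved MSJ for a class of special flows over rotations of bounded type. Zhai [Zh] proved it over almost every rotation for a roof with one asymmetric logarithmic singularity. Higher genus, symmetric singularities and typical von Neumann flows are all listed as open in [Zh]. Theorem B settles these three cases. Recall that typical minimal flows of genus at least two are weakly mixing but not mixing [U1, U2], while typical components with saddle loops are mixing [Rv].

Disjointness of rescalings was proved for typical Arnold flows on the torus, with two exceptional ratios, in [KLU]. See [BK, DK] for symmetric singularities over rotations and for von Neumann flows. Berk and Ulcigrai [BU] proved it for typical minimal flows of higher genus and *rational* $a,b$. They state the higher genus case with saddle loops as an open problem. Property 2 solves that problem and removes the rationality assumption.

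### Method

We do not use Ratner's property or mixing. We show that every non-product ergodic self-joining is a limit of averages of the measures $\Delta_t$, and that large values of $t$ cannot contribute. This is the scheme of King's theorem on mixing rank one maps [Ki].

Our towers, however, are towers for the base map only, and different columns are sheared against each other by the roof. We deal with this using two nested towers, van der Corput's inequality, and an ergodic theorem that is uniform over all time-$D$ maps (Proposition 4.2). Towers with logarithmically small drift were used in [CFKU, Zh], and convexity of Birkhoff sums of the roof was used in [U1].

We quote two general facts.

* **(J1)** A weakly mixing flow with 2-fold minimal self-joinings has MSJ [Ry, RT].
* **(J2)** A weakly mixing flow with MSJ has no nontrivial factors, and its centralizer consists of its time-$t$ maps. Two such flows are isomorphic or disjoint [JR].

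**Conventions.** $S_ng$ denotes the Birkhoff cocycle of $g$ over $T$, for $n\in\mathbb Z$. We often work with sequences and suppress their index. The symbols $o_P(1)$ and $O_P(1)$ mean convergence to zero in probability and tightness. "W.h.p." means with probability tending to one.

## 2. Two conditions of full measure

**(D1)** There are $C$ and $\gamma\in(0,1)$ such that $\big|S_n1_I(x)-n|I|\big|\le Cn^{1-\gamma}$ for all $x$, all $n\ge1$ and all intervals $I$.

This implies ergodicity. By Koksma's inequality it gives
$$\Big|S_ng-n\int g\Big|\le Cn^{1-\gamma}\operatorname{Var}g. \tag{2.1}$$

A *rigid sequence* is a sequence of towers $(J,h,\beta)$ with $h\to\infty$ such that:

* the floors $T^iJ$, $0\le i<h$, are disjoint open intervals missing $\Sigma$, and $h|J|\to1$;
* $r_0\le2|J|$ on at least one floor;
* $T^hx=x+\beta$ on $J$, and $\theta:=h|\beta|$ satisfies $(\log h)^{-2}\le\theta\to0$.

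**(D2)** There are two rigid sequences, the *tall towers* $(J,h,\beta)$ and the *short towers* $(J',h',\beta')$, such that
$$\theta\log h\to0,\qquad h=h_0+\ell h',\qquad \ell\to\infty,\qquad 0\le h_0=o(h),$$
and $T^{h_0+lh'}J\subset J'$ for $0\le l<\ell$.

The intervals $T^{h_0+lh'}J=T^{h_0}J+l\beta'$ are disjoint and lie in $J'$. Hence, eventually,
$$|J|\le|\beta'|\le 2/h. \tag{2.2}$$

**Proposition 2.1.** *Almost every IET satisfies (D1) and (D2).*

*Proof.* We use standard facts about Rauzy–Veech induction; see [Vi]. The Rauzy class contains a permutation that sends the first interval $I_A$ to the last position and the last interval $I_Z$ to the first. Fix a loop $\Gamma$ at this permutation whose matrix is positive. *Stage $n$* is the moment when the induction path completes its $n$-th successive disjoint copy of $\Gamma$. The following hold.

(a) The heights of the towers at stage $n$ have uniformly bounded ratios and are at least $2^n$.

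(b) For almost every $T$ these heights are at most $e^{Cn}$. This follows from ergodicity of the Zorich map and log-integrability of its cocycle.

(c) Given the path up to stage $n$, the normalized length vector $\lambda$ at stage $n$ has density proportional to $(\sum_a h_a\lambda_a)^{-d}$, where the $h_a$ are the heights. By (a), this density is uniformly bounded below.

(d) The matrix of a path containing $k$ disjoint copies of $\Gamma$ maps the simplex to a set of Hilbert diameter $O(\kappa^k)$, for a fixed $\kappa<1$.

*Proof of (D1).* Apply (d) between stages $n$ and $2n$. An orbit crossing a tower of stage $2n$ visits each floor $F$ of stage $n$ with frequency $|F|(1+O(\kappa^n))$. Any interval is a union of such floors, up to two pieces of length at most $2^{-n}$. An orbit of length $N$ consists of complete crossings and two segments of length at most $e^{2Cn}$. Taking $n=\lfloor(\log N)/(3C)\rfloor$ gives (D1).

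*Proof of (D2).* Fix $\ell\ge2$, and put
$$\Lambda=1-\lambda_Z,\qquad b=1-\lambda_A-\ell\Lambda,\qquad t_j=\frac1{j\log j\log\log j},$$
$$E_j=\{\lambda:\ \lambda_A>(1-1/\ell)\Lambda,\ \ t_j<b<2t_j\}.$$
The hyperplane $b=0$ meets the open subset of the simplex defined by the first inequality.

Let $n_j=\lfloor Kj\log j\rfloor$ with $K$ large. Partition the simplex at stage $n_j$ according to the path up to stage $n_{j+1}$. By (d), the pieces have diameter at most $j^{-2}$ for large $j$. So the pieces contained in $E_j$ have total measure at least $c_\ell t_j$.

The event of lying in such a piece is determined at stage $n_{j+1}$. By (c), its conditional probability at stage $n_j$ is at least $c'_\ell t_j$. Since $\sum t_j=\infty$, Lévy's conditional Borel–Cantelli lemma shows that, almost surely, $\lambda\in E_j$ at stage $n_j$ for infinitely many $j$.

At such a stage, in normalized coordinates, the induced map sends $I_A=[0,\lambda_A)$ to $I_A+b+\ell\Lambda$. It translates $I_Z=[\Lambda,1)$ by $-\Lambda$. Thus $I_A$ makes $\ell$ disjoint visits to $I_Z$ and then lands on $I_A+b$.

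Let $J$ and $J'$ be the interiors of $I_A$ and $I_Z$ in the original coordinates, and put $h_0=h_A$ and $h'=h_Z$. For $j$ large, both towers have measure $1-O(1/\ell)$, and
$$\theta'\asymp1/\ell,\qquad \theta\asymp \ell t_j,\qquad \log h\asymp\log h'\asymp j\log j.$$

In Rauzy–Veech induction, each interior left endpoint of an induced interval hits $\Sigma_0$ before it returns. Applied to $I_Z$, this gives the condition on $r_0$ for the short tower. It also gives it for the tall tower, whose last visit to $I_Z$ is at distance $|\beta|\le|J|$ from the left endpoint.

Finally, let $\ell\to\infty$, choosing $j$ large enough for each $\ell$. ∎

## 3. Estimates for the roof function

Until Section 7, $T$ satisfies (D1) and (D2), and $f$ is of type (L) or (N). In both cases
$$|f''|\le Cr^{-2},\qquad |f'|\le C/r,\qquad f\le C\log(1/r).$$
We rescale time so that $\int f=1$, and give $f$ arbitrary positive values on $\Sigma$. The flow acts on $X=\{(x,s):0\le s<f(x)\}$ with $d\mu=dx\,ds$.

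Functions of $x$ are also regarded as functions of $p=(x,s)$. Since $f\in L^2$, a set of $x$ of Lebesgue measure $\varepsilon$ corresponds to a set of $\mu$-measure $O(\sqrt\varepsilon)$.

Write $[x,u]=\phi_u(x,0)$, so that $[T^nx,u]=[x,u+S_nf(x)]$. Define the horizontal shift by $\psi_\delta(x,s)=[x+\delta \bmod 1,s]$. Translation is continuous in $L^1$, so
$$(\psi_\delta)_*\mu\to\mu\quad\text{in total variation as }\delta\to0. \tag{3.1}$$
Put
$$\sigma_n(x,\delta)=S_nf(x+\delta)-S_nf(x),\qquad R_k(x,n)=\sum_{|i|\le n}r(T^ix)^{-k}.$$

**Lemma 3.1.**

(a) *We have $\operatorname{Leb}\{R_2(\cdot,n)>A^2n^2\}\le C/A$. Also $R_1(\cdot,n)=O_P(n\log n)$, and*
$$\max_{0\le i\le n}|S_if-i|=O_P(n^{1-\gamma}\log n).$$

(b) *If $4\delta^2R_2(x,n)\le1$ and $|i|\le n$, then $T^i(x+\delta)=T^ix+\delta$, and*
$$|\sigma_i(x,\delta)|\le C|\delta|R_1(x,n),\qquad |\partial_\delta\sigma_i(x,\delta)-S_if'(x)|\le C|\delta|R_2(x,n).$$

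(c) *We have $\limsup_{n}\operatorname{Leb}\{|S_nf'|\le\varepsilon n\}\le C\varepsilon$.*

*Proof.* (a) Remove the set where $r(T^ix)<1/(An)$ for some $|i|\le n$. It has measure $O(1/A)$. On its complement, the integrals of $R_2$ and $R_1$ are $O(An^2)$ and $O(n\log(An))$. Now use Markov's inequality. For the last claim, apply (2.1) to $f1_{\{r\ge n^{-2}\}}$, whose variation is $O(\log n)$.

(b) We have $|\delta|\le r(T^ix)/2$ for all $|i|\le n$. Apply the mean value theorem.

(c) In case (N), $S_nf'/n\to\int f'\ne0$ uniformly by (2.1).

In case (L), let $I$ be a component of $(0,1)\setminus\bigcup_{0\le i<n}T^{-i}\Sigma_0$. By (D1), the lengths of these components tend to zero uniformly, so we may ignore the leftmost one. Then $T^iI$ has its left endpoint in $\Sigma_0$ for some $i<n$.

Some point lies in at least $n|I|/2$ of the intervals $T^lI$ with $0\le l<n/2$. Hence $I\cap T^bI\neq\emptyset$ for at least $n|I|/2$ values of $b\in[0,n/2)$. For one choice of sign, all the indices $i\pm b$ lie in $[0,n)$. Each interval $T^{i\pm b}I$ meets $T^iI$ and misses $\Sigma_0$, so $r_0\le2|I|$ on it. Therefore, on $I$ and for large $n$,
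$$S_nf''\ge \frac{n|I|}2\cdot\frac c{4|I|^2}-Cn\ge\frac{cn}{10|I|}.$$
So $\{|S_nf'|\le\varepsilon n\}$ occupies at most a fraction $20\varepsilon/c$ of $I$. ∎

For small $\varepsilon>0$ let $\Omega_n(\varepsilon)=\{x:R_2(x,n)\le\varepsilon^{-2}n^2\}$. Its complement has Lebesgue measure $O(\varepsilon)$. For $x\in\Omega_n(\varepsilon)$, $0\le i\le n$ and $0\le\delta\le\varepsilon^4/n$, part (b) gives
$$|S_if'(x+\delta)-S_if'(x)|\le C\varepsilon^2n. \tag{3.2}$$
This yields the following shearing statement.

**(S)** *If $x\in\Omega_n(\varepsilon)$, $|S_if'(x)|\ge\varepsilon n$, and $\delta$ is uniform on $[0,\varepsilon^4/n]$, then $\sigma_i(x,\delta)$ is distributed on an interval $V$ with $|V|\ge\varepsilon^5/2$, with density $(1+O(\varepsilon))/|V|$.*

### Test functions

Let $X^\circ=\{(x,s):x\notin\Sigma,\ 0<s<f(x)\}$. Let $\mathcal C$ be the real span of the constants and the functions $H\circ\phi_t$, with $H\in C_c^\infty(X^\circ)$ and $t\in\mathbb R$. It is invariant under the flow and under the derivative $\partial$ along the flow. Its elements are bounded and Lipschitz along orbits.

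The space $\partial^2\mathcal C$ is dense in the space $L^2_0$ of real mean-zero functions. Indeed, if $F\perp\partial^2\mathcal C$, then each function $t\mapsto\langle F,H\circ\phi_t\rangle$ is affine and bounded. So $F$ is invariant, hence constant.

**Lemma 3.2.** *Let $H,H'\in\mathcal C$.*

(a) *If $U\to\infty$ and $\delta_0U\log U\to0$, then*
$$\sup_{|\delta|\le\delta_0,\ |u|\le U}\big|H[x+\delta,u]-H[x,u]\big|=o_P(1).$$

(b) *If $n\to\infty$ and $|t-n|\le\sqrt n$, then*
$$\sup_\delta\big|H(\phi_t\psi_\delta p)-H(\phi_{t-\sigma_n(x,\delta)}p)\big|=o_P(1).$$
*The supremum is over $|\delta|\le1/n$ with $4\delta^2R_2(x,n)\le1$.*

(c) *If $h\to\infty$ and $U=(\log h)^4$, then*
$$\sup_{|a|,|b|\le U}\left|\frac1{\sqrt h}\int_0^{\sqrt h}H(\phi_{t+a}p)H'(\phi_{t+b}p)\,dt-\langle H\circ\phi_a,H'\circ\phi_b\rangle\right|=o_P(1).$$

*Proof.* By linearity, and absorbing fixed time shifts, we may assume in (a) and (c) that $H\in C_c^\infty(X^\circ)$, and that $H'$ is in $C_c^\infty(X^\circ)$ or constant.

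(a) Extend $H$ by zero to $\mathbb R^2$. For $|u|\le U$,
$$H[x,u]=\sum_{|i|\le CU}H(T^ix,u-S_if(x)), \tag{3.3}$$
and at most one term is nonzero. Apply Lemma 3.1(a) and (b).

(b) The two points are $[T^nx+\delta,u]$ and $[T^nx,u]$, where $u=s+t-S_nf(x+\delta)$. By Lemma 3.1, w.h.p. $|u|\le n^{1-\gamma/2}$ for all the allowed $\delta$. Apply (a) at the point $T^nx$.

(c) Let $n$ be the number of roof crossings up to time $\sqrt h$. Then $n/\sqrt h\to1$ almost everywhere. The time average equals $S_ng(x)/\sqrt h+O(U/\sqrt h)$, where
$$g(x)=\int H(x,s)H'[x,s+b-a]\,ds.$$
The function $g$ is uniformly bounded, and $\int g$ is the inner product in the statement.

Let $E$ be the set where $r(T^ix)<U^{-2}$ for some $|i|\le CU$. It is a union of $O(U^2)$ intervals and has measure $O(1/U)$. By (3.3), $g$ is locally Lipschitz off $E$ with constant $O(U^3)$. So $g1_{E^c}$ and $1_E$ have variation $O(U^3)$. Now (2.1) gives
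$$S_ng/n=\int g+O(U^{-1}+U^3n^{-\gamma}).\qquad∎$$

## 4. Two consequences of shearing

**Proposition 4.1.** *There is $u_1>0$ such that, for all $|u|\le u_1$ and all $\Psi$ in the algebraic tensor product $\mathcal C\otimes\mathcal C$,*
$$\limsup_{|t|\to\infty}|\Delta_{t+u}(\Psi)-\Delta_t(\Psi)|\le\|\Psi\|_\infty .$$

*Proof.* By exchanging the coordinates, we may assume $t\to+\infty$. Let $n=\lfloor t\rfloor$, and let $\mathbb E_\delta$ denote the average over $[0,\varepsilon^4/n]$. The set $Y=\Omega_n(\varepsilon)\cap\{|S_nf'|\ge\varepsilon n\}$ has $\mu$-measure $1-O(\sqrt\varepsilon)$ for large $n$. By (3.1) and Lemma 3.2(b),
$$\Delta_{t+u}(\Psi)=\int_Y\mathbb E_\delta\,\Psi\big(p,\phi_{t+u-\sigma_n(x,\delta)}p\big)\,d\mu+O(\sqrt\varepsilon)\|\Psi\|_\infty+o(1).$$
Compare this with the same formula for $u=0$. By (S), the upper limit of the difference is at most $C(\sqrt\varepsilon+|u|\varepsilon^{-5})\|\Psi\|_\infty$. Choose $\varepsilon$, and then $u_1$. ∎

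**Proposition 4.2 (uniform ergodic theorem).** *The flow is weakly mixing. Moreover, for all $H\in L^2_0$ and $c>0$,*
$$\lim_{M\to\infty}\ \sup_{|D|\ge c}\Big\|\frac1M\sum_{j=1}^MH\circ\phi_{jD}\Big\|_2=0.$$

*Proof.* The norm is the same for $D$ and $-D$. We first consider a sequence $D\to+\infty$, and write $H_j=H\circ\phi_{jD}$.

Pass to a subsequence on which $\langle H_j,H\rangle$ converges for every $j$ and every $H\in L^2_0$. The limit is a positive definite sequence in $j$. Its averages over intervals of length $M$ therefore converge, uniformly in the position of the interval, to a number $\kappa(H)\ge0$. We have
$$\kappa(H)^{1/2}=\lim_{M}\lim_D\Big\|\frac1M\sum_{j=1}^MH_j\Big\|_2,$$
so $\kappa^{1/2}$ is a continuous seminorm.

We claim that $\kappa=0$. It suffices to fix $H\in\partial\mathcal C$ and prove $\kappa(\partial H)=0$. The idea is that averages over two distant blocks of indices nearly agree, while a small horizontal shift shears only one of the blocks.

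*Step 1: discarding strongly sheared terms.* Put
$$a_j=S_{j\lfloor D\rfloor}f'(x),\qquad \tau_j(\delta)=\sigma_{j\lfloor D\rfloor}(x,\delta).$$
Pass to a further subsequence on which each $|a_j|/D$ converges in law on $[0,\infty]$. If $K\to\infty$ slowly enough, then for every fixed $j$,
$$a_j1_{\{|a_j|\le K^2D\}}=O_P(D). \tag{4.1}$$
In particular,
$$\text{w.h.p.}\quad |a_j|\le K^{1/2}D\quad\text{or}\quad|a_j|>K^2D. \tag{4.2}$$

Let $\chi_j=1_{\{|a_j|\le KD\}}$, and let $\mathcal AF$ be the average of $F\circ\psi_\delta$ over $0\le\delta\le1/(KD)$. In this range, $\tau_j(\delta)=\delta a_j+o_P(1)$ by Lemma 3.1. So by Lemma 3.2(b), $\mathcal AH_j(p)$ is, up to $o_P(1)$, the average of $H_j(\phi_{-u}p)$ over $u$ between $0$ and $a_j/(KD)$.

The function $H$ has a bounded derivative and a bounded primitive along the flow. Hence (4.2) gives, for each fixed $j$,
$$\|\mathcal AH_j-\chi_jH_j\|_2\to0. \tag{4.3}$$
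The same holds for $\partial H$ and for each $H\circ\phi_u$.

*Step 2: two blocks.* Fix a small $\varepsilon$, put $u_0=\varepsilon^6$, and fix $M$. Let $N\to\infty$ so slowly that $N\le\min(K^{1/2},\log D)$, and so that (4.2), (4.3) and the convergence of the correlations are uniform in $j\le N+M$. We require this for the three functions $H$, $\partial H$ and $H\circ\phi_{u_0}$. Define
$$g(p,u)=\frac1M\sum_{j=1}^M\chi_j(p)H_j(\phi_up),\qquad g^*(p,u)=\frac1M\sum_{j=N+1}^{N+M}\chi_j(p)H_j(\phi_up).$$

Below, $e_M$ denotes a quantity that depends only on $M$ and $H$ and tends to $0$ as $M\to\infty$. The averages of $H_j$ over the two blocks differ by at most $e_M+o(1)$ in $L^2$, as one sees by expanding the square.

For uniformly bounded $F$, (3.1) gives
$$\|\mathcal AF\|_2\le\|F\|_2+o(1),\qquad \langle\mathcal AF,\partial H\rangle=\langle F,\partial H\rangle+o(1).$$
Together with (4.3), this yields
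$$\|g(\cdot,u)-g^*(\cdot,u)\|_1\le e_M+o(1)\qquad(u\in\{0,u_0\}), \tag{4.4}$$
$$\kappa(\partial H)\le C\|\partial_ug^*(\cdot,0)\|_1+e_M+o(1). \tag{4.5}$$

*Step 3: shearing the second block.* Let $n=(N+M)\lfloor D\rfloor$, $x\in\Omega_n(\varepsilon)$ and $0\le\delta\le\varepsilon^4/n$. Note that $\delta D\to0$. The following estimates are uniform in $\delta$.

By (3.2) and (4.2), w.h.p. $\chi_j(\psi_\delta p)=\chi_j(p)$ for all $j$ in the two blocks. For $j\le M$, Lemma 3.1 and (4.1) show that
$$\tau_j(\delta)=o_P(1)\quad\text{on }\{|a_j|\le K^2D\}. \tag{4.6}$$
Thus $g(\psi_\delta p,u)=g(p,u)+o_P(1)$.

Now let $i<j$ lie in the second block, with $\chi_i=\chi_j=1$. Then $a_j-a_i=a_{j-i}(T^{i\lfloor D\rfloor}x)$ has modulus at most $K^2D$. Applying (4.1) and (4.6) at the point $T^{i\lfloor D\rfloor}x$, we get
$$a_j-a_i=o_P(n),\qquad \tau_j(\delta)-\tau_i(\delta)=o_P(1). \tag{4.7}$$

Let $i=i(x)$ be the first index in the second block with $\chi_i=1$. Let $Y$ be the set of $x\in\Omega_n(\varepsilon)$ for which this index exists and $|a_i|\ge\varepsilon n$. On $Y$, Lemma 3.2(b) and (4.7) give
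$$g^*(\psi_\delta p,u)=g^*(p,u-\tau_i(\delta))+o_P(1).$$
Use (4.4) at both $p$ and $\psi_\delta p$, and average over $\delta$. We obtain
$$\int_Y\mathbb E_\delta\big|g^*(p,u-\tau_i(\delta))-g^*(p,u)\big|\,d\mu\le2e_M+o(1)\qquad(u\in\{0,u_0\}).$$

By (S), $\tau_i(\delta)$ has density at least $1/(2|V|)$ on an interval $V$ of length at least $2u_0$. The intervals $-V$ and $u_0-V$ overlap in at least half of their length. The triangle inequality on the overlap gives
$$\int_Y|g^*(p,u_0)-g^*(p,0)|\,d\mu\le16e_M+o(1).$$
Since $|\partial_u^2g^*|\le C$, it follows that
$$\int_Y|\partial_ug^*(p,0)|\,d\mu\le Cu_0+16e_M/u_0+o(1).$$

On $\Omega_n(\varepsilon)\setminus Y$, (4.7) shows that w.h.p. every $j$ in the second block with $\chi_j=1$ satisfies $|a_j|\le2\varepsilon n$. So Lemma 3.1(c) gives
$$\int_{Y^c}|\partial_ug^*(p,0)|\,d\mu\le C\sqrt\varepsilon+\frac CM\sum_{j=N+1}^{N+M}\mu\{|a_j|\le2\varepsilon n\}+o(1)\le C'\sqrt\varepsilon+o(1).$$
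The constants do not depend on $M$ or $\varepsilon$. In (4.5), let $M\to\infty$ and then $\varepsilon\to0$. This proves $\kappa=0$.

*Step 4: conclusion.* An eigenfunction with eigenvalue $\xi\neq0$ would contradict $\kappa=0$ along multiples of $2\pi/|\xi|$. So the flow is weakly mixing.

Suppose the displayed statement fails along sequences $M'\to\infty$ and $D\to D_\infty\in[c,\infty]$. Splitting the sum into blocks shows that $\limsup_D\|\frac1M\sum_{j\le M}H_j\|_2$ is bounded below, uniformly in $M$ and along every subsequence. If $D_\infty=\infty$, this contradicts $\kappa=0$. If $D_\infty<\infty$, it contradicts the ergodicity of $\phi_{D_\infty}$. ∎

## 5. Joinings on a rigid tower

Write $\Phi_t=\phi_t\times\phi_t$, and write points of $X\times X$ as $z=(p,q)$, with $p=(x,s)$ and $q=(y,s')$. Weak convergence of measures on $X\times X$ means convergence on products $G\otimes H$ of bounded measurable functions. When the marginals converge to $\mu$ in total variation, it suffices to test $G,H\in\mathcal C$.

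Fix any rigid sequence $(J,h,\beta)$. Call a sequence of probability measures $\tilde\rho$ *admissible* if
$$\tilde\rho=|\beta|\int_0^{1/|\beta|}(\Phi_t)_*\lambda\,dt,$$
where the marginals of $\lambda$ converge to $\mu$ in total variation. A constant sequence equal to a self-joining is admissible.

W.h.p. $x\in T^iJ$ and $y\in T^jJ$ for some $0\le i,j<h$. Put
$$\bar x=T^{-i}x,\qquad\bar y=T^{-j}y,\qquad v=\bar y-\bar x,\qquad D_m(z)=S_{mh}f(x)-S_{mh}f(y).$$

**Proposition 5.1.** *Suppose an admissible sequence $\tilde\rho$ converges weakly to an ergodic self-joining $\rho\ne\mu\otimes\mu$. Then, with respect to $\tilde\rho$,*
$$D_1=o_P(1)\qquad\text{and}\qquad v=O_P(|\beta|).$$

We begin with estimates for $D_m$. Let $J^\varepsilon$ be the set of points of $J$ at distance at least $\varepsilon/h$ from its ends. The first $h$ iterates of such a point are $|J|$-separated and stay at distance at least $\varepsilon/h$ from $\Sigma$. Hence
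$$|S_if'|\le C_\varepsilon h\log h,\qquad |S_if''|\le C_\varepsilon h^2\qquad\text{on }J^\varepsilon,\quad 0\le i\le h. \tag{5.1}$$
Put $Q=S_hf$. In case (L), the floor on which $r_0\le2|J|$ gives $Q''\ge c'h^2$ on $J$.

Let $Z^\varepsilon=\{\bar x,\bar y\in J^{2\varepsilon}\}$. It has probability $1-O(\sqrt\varepsilon)-o(1)$. Let $M=o(1/\theta)$. On $Z^\varepsilon$, for $0\le m\le M+2$, the cocycle identity gives
$$S_{mh}f(x)=\sum_{l<m}Q(\bar x+l\beta)+S_if(\bar x+m\beta)-S_if(\bar x), \tag{5.2}$$
and likewise for $y$. Since $M\le(\log h)^2$, (5.1) and the mean value theorem give, for $m\le M$,
$$|D_m|\le(\log h)^4,\qquad D_{m+2}-2D_{m+1}+D_m=-\beta v\,Q''(\zeta_m)+O_\varepsilon(\theta^2), \tag{5.3}$$
with $\zeta_m\in J^\varepsilon$.

**Lemma 5.2.** *Assume the hypothesis of Proposition 5.1, and let $M=o(1/\theta)$. There is no sequence of sets $B$ with $\liminf\tilde\rho(B)>0$ such that*
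$$\sup_{z\in B}\Big\|\frac1M\sum_{m=1}^MH\circ\phi_{D_m(z)}\Big\|_{L^2(\mu)}\to0\qquad\text{for every }H\in L^2_0. \tag{5.4}$$

*Proof.* We first show that, uniformly in $m\le M$,
$$\int G(p)H(\phi_{D_m(z)}q)\,d\tilde\rho\to\rho(G\otimes H)\qquad(G,H\in\mathcal C). \tag{5.5}$$
Consider the map $\Theta_mz=\Phi_{S_{mh}f(x)}z$. W.h.p. we have $s<f(T^{mh}x)$, and on this set $\Theta_m$ is injective. On each $\Phi$-orbit it is a piecewise translation. The translation length is $O_P(Mh)=o_P(1/|\beta|)$. So $\Theta_m$ changes $\tilde\rho$ by $o(1)$ in total variation. On the other hand, w.h.p.
$$\Theta_mz=\big([x+m\beta,s],\ [y+m\beta,s'+D_m]\big).$$
Since $|m\beta|\le1/h$ and $|D_m|\le(\log h)^4$, Lemma 3.2(a) gives (5.5).

Now suppose that (5.4) holds. For $H\in\mathcal C$ of mean zero, put
$$F(z)=\Big|\frac1M\sum_mH(\phi_{D_m(z)}q)\Big|^2,\qquad \bar F(z)=\Big\|\frac1M\sum_mH\circ\phi_{D_m(z)}\Big\|_2^2.$$

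The functions $D_m$ vary slowly along orbits. Indeed, w.h.p.
$$S_{mh}f(T^ax)-S_{mh}f(x)=\sigma_a(x,m\beta),$$
and by Lemma 3.1 this is $o_P(1)$, uniformly in $0\le a\le C\sqrt h$ and $m\le M$. The same holds for $y$. Hence
$$\sup_{m\le M,\ 0\le t\le\sqrt h}|D_m(\Phi_tz)-D_m(z)|=o_P(1).$$
So $\bar F(\Phi_tz)=\bar F(z)+o_P(1)$ in this range. By Lemma 3.2(c) applied at $q$,
$$\frac1{\sqrt h}\int_0^{\sqrt h}F(\Phi_tz)\,dt=\bar F(z)+o_P(1).$$

For $t\le\sqrt h$, the map $\Phi_t$ changes $\tilde\rho$ by $o(1)$ in total variation. Averaging over $t$ therefore gives, for every $\epsilon>0$,
$$\int_{\{\bar F\le\epsilon\}}F\,d\tilde\rho\le\int_{\{\bar F\le2\epsilon\}}\bar F\,d\tilde\rho+o(1)\le2\epsilon+o(1).$$
By (5.4), $\int_BF\,d\tilde\rho\to0$.

Along a subsequence, the first marginal of $\tilde\rho|_B$ converges weakly to a nonzero measure $\mu_1\le\mu$. Take $G,H\ge0$ in (5.5), average over $m$, and restrict the integral to $B$. Applying the previous paragraph to $H-\mu(H)$, we get
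$$\rho(G\otimes H)\ge\mu_1(G)\mu(H).$$
Thus $\rho\ge\mu_1\otimes\mu$, and $\rho$ is not singular with respect to $\mu\otimes\mu$. Both measures are ergodic, so they are equal. This is a contradiction. ∎

*Proof of Proposition 5.1.* We pass to subsequences freely.

Suppose $D_1$ is not $o_P(1)$. Then for some $\varepsilon,c>0$, the sets $B=Z^\varepsilon\cap\{|D_1|\ge c\}$ have measure bounded below. Choose $M\to\infty$ with $M^2\theta\to0$. The second differences in (5.3) are $O_\varepsilon(\theta)$, so $D_m=mD_1+o(1)$ uniformly on $B$. Proposition 4.2 now gives (5.4), contradicting Lemma 5.2.

Suppose next that $v/\beta$ is not tight. Then there are $\varepsilon>0$ and $A\to\infty$ such that the sets $B=Z^\varepsilon\cap\{|v|\ge A|\beta|\}$ have measure bounded below. Necessarily $A\le1/\theta$. Take $M=\lfloor A^{-1/4}/\theta\rfloor$.

The spectral measure of any $H\in L^2_0$ has no atom at $0$. So (5.4), and hence a contradiction, will follow once we show that
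$$\sup_{z\in B}\Big|\frac1M\sum_{m=1}^Me^{i\xi D_m(z)}\Big|\to0\qquad\text{for every }\xi\ne0. \tag{5.6}$$

*Case (L).* Put $b=\theta h|v|$, so that $A\theta^2\le b\le\theta$. By (5.3), the second differences of $D_m$ have constant sign and modulus comparable to $b$. Van der Corput's second derivative test, in its form for second differences, bounds the average in (5.6) by
$$C_{\xi,\varepsilon}\big(b^{1/2}+M^{-1}b^{-1/2}\big)\le C'_{\xi,\varepsilon}\big(\theta^{1/2}+A^{-1/4}\big).$$
To recall why, the monotone sequence $\xi(D_{m+1}-D_m)$ passes near $O(Mb+1)$ multiples of $2\pi$. Discard the $O(b^{-1/2})$ terms within $b^{1/2}$ of each multiple, and apply the Kusmin–Landau inequality on the remaining ranges.

*Case (N).* Here $f'$ is bounded and $Q'/h\to\int f'\ne0$ uniformly. By (5.2), uniformly on $B$,
$$D_{m+1}-D_m=-hv\Big(\int f'+o(1)\Big)+O(\theta)=D_1(1+o(1)).$$
In particular $M|D_1|\ge cA^{3/4}\to\infty$. Since $D_1=o_P(1)$, we may shrink $B$ slightly so that $D_1\to0$ uniformly on it.

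Split the sum into blocks of length $P=\lfloor2\pi/|\xi D_1|\rfloor=o(M)$. On each block the phases are equally spaced around the circle, up to $o(1)$. This proves (5.6). ∎

## 6. Proof of Theorem B

We now use both sequences in (D2). The symbols $i,j,\bar x,\bar y,v$ refer to the tall tower, and $v',D_1'$ to the short tower. Put $k=j-i$, so that $y=T^kx+v$.

**Lemma 6.1.** *Suppose $\tilde\rho$ is admissible for the short towers and converges weakly to a non-product ergodic self-joining. Then $k=O_P(h')=o_P(h)$.*

*Proof.* W.h.p. $i=h_0+l_1h'+a_1$ and $j=h_0+l_2h'+a_2$, with $0\le l_1,l_2<\ell$ and $0\le a_1,a_2<h'$. The projections of $x$ and $y$ to $J'$ then lie in $T^{h_0}J+l_1\beta'$ and $T^{h_0}J+l_2\beta'$. By (2.2),
$$|l_1-l_2|\le|v'/\beta'|+1.$$
This is tight by Proposition 5.1. ∎

**Proposition 6.2.** *Every ergodic self-joining $\rho\neq\mu\otimes\mu$ is a weak limit of measures $\int\Delta_t\,d\nu(t)$, where the $\nu$ are probability measures on $\mathbb R$.*

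*Proof.* Probabilities refer to $\rho$. Proposition 5.1 and Lemma 6.1 give
$$v=O_P(|\beta|),\qquad D_1'=o_P(1),\qquad |k|\le k_*:=\lceil\sqrt\ell\,h'\rceil=o(h)\ \text{ w.h.p.}$$
Since $\theta\log h\to0$, (5.1) gives
$$\max_{0\le a\le h}|S_af(\bar y)-S_af(\bar x)|=o_P(1). \tag{6.1}$$

*Step 1: $S_kf$ is almost constant on the floor containing $x$.* By Lemma 3.1 applied at $y$, we have $S_{h'}f(T^kx)=S_{h'}f(y)+o_P(1)$. W.h.p. $T^{h'}x=x+\beta'$, so the cocycle identity gives
$$\sigma_k(x,\beta')=S_{h'}f(T^kx)-S_{h'}f(x)=-D_1'+o_P(1)=o_P(1).$$

By (2.2), $\beta'^2R_2(x,k_*)=o_P(1)$. So Lemma 3.1(b) shows that $\sigma_k(x,\delta)=\delta S_kf'(x)+o_P(1)$, uniformly in $|\delta|\le|\beta'|$. Taking $\delta=\beta'$ shows that $\beta'S_kf'(x)=o_P(1)$. As $|J|\le|\beta'|$, we conclude that
$$\sup_{|\delta|\le|J|}|\sigma_k(x,\delta)|=o_P(1). \tag{6.2}$$

*Step 2: one time shift works across the whole floor.* Define the difference of heights in the tower,
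$$\tau(z)=(S_jf(\bar y)+s')-(S_if(\bar x)+s).$$
For $\xi\in J$ let $p_\xi=[T^i\xi,s]$. A direct computation gives $\phi_\tau p_\xi=[T^j\xi,s'+e]$, where
$$e=S_jf(\bar y)-S_jf(\bar x)-\sigma_k(x,\xi-\bar x).$$
By (6.1) and (6.2), $e=o_P(1)$ uniformly in $\xi$. Hence, for $\Psi\in\mathcal C\otimes\mathcal C$,
$$\sup_{\xi\in J}|\Psi(p_\xi,\phi_\tau p_\xi)-\Psi(p,q)|=o_P(1). \tag{6.3}$$

*Step 3: the time shift is constant along most of a column.* Each $z$ with $x$ in the tower can be written uniquely as $\Phi_tz_0$, where $z_0=((\bar x,0),q_0)$ and $0\le t<S_hf(\bar x)$. By invariance, $d\rho=d\hat\rho(z_0)\,dt$ in these coordinates. The $\bar x$-marginal of $\hat\rho$ is Lebesgue measure on $J$.

Put $t_*=S_hf(\bar x)/2$ and $\tau^*(z_0)=\tau(\Phi_{t_*}z_0)$. Set $\tau^*=0$ where this is undefined. By (6.1),
$$|\tau(z)|\le\sum_{|a|\le k_*}f(T^ax)+O_P(1)=o_P(h).$$
Also $t_*\ge ch$ and $S_hf(\bar y)=2t_*+o_P(1)$. The second coordinate of $\Phi_{t_*}z_0$ is $[\bar y,t_*+\tau(z)]$, and w.h.p. $0\le t_*+\tau(z)<S_hf(\bar y)$. Therefore $\tau(z)=\tau^*(z_0)$ w.h.p.

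*Step 4: averaging.* Averaging (6.3) over $\xi\in J$ gives
$$\rho(\Psi)=\int\frac{d\hat\rho(z_0)}{|J|}\int_J\sum_{i<h}\int_0^{f(T^i\bar x)}\Psi\big([T^i\xi,s],\phi_{\tau^*(z_0)}[T^i\xi,s]\big)\,ds\,d\xi+o(1).$$
Replace the upper limit $f(T^i\bar x)$ by $f(T^i\xi)$. The error is at most
$$2\|\Psi\|_\infty\sup_{|\delta|\le|J|}\|f(\cdot+\delta)-f\|_1=o(1).$$
The inner expression is then the integral of $\Psi(p,\phi_{\tau^*}p)$ over the part of $X$ above the tower. This equals $\Delta_{\tau^*}(\Psi)+o(1)$, uniformly in $z_0$. Take $\nu$ to be the law of $\tau^*$ under $\hat\rho/|J|$. ∎

### Proof of property 1

Weak mixing is part of Proposition 4.2. Let $\rho$ be a non-product ergodic self-joining, and take the sequence $\nu$ from Proposition 6.2.

Suppose that $\nu([-R,R])\to0$ for every $R$. Put $\rho_u=(\mathrm{id}\times\phi_u)_*\rho$. By Proposition 4.1,
$$|\rho_u(\Psi)-\rho(\Psi)|\le\|\Psi\|_\infty\qquad(|u|\le u_1,\ \Psi\in\mathcal C\otimes\mathcal C).$$
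These test functions include a dense subspace of $C_0(X^\circ\times X^\circ)$. So $\rho_u-\rho$ has total variation norm at most $1$, whereas mutually singular probability measures are at distance $2$.

Both measures are ergodic, so $\rho_u=\rho$ for small $u$, and hence for all $u$. Ergodicity of $\phi$ then forces $\rho=\mu\otimes\mu$, a contradiction.

Thus, along a subsequence, the restrictions of $\nu$ to some bounded interval converge to a nonzero measure $\nu_0$. We get $\rho\ge\int\Delta_t\,d\nu_0(t)$. The right side is invariant, so by ergodicity it is a multiple of $\rho$. The function $(p,\phi_tp)\mapsto t$ is invariant, hence almost surely constant. So $\rho=\Delta_t$ for some $t$.

This proves 2-fold minimal self-joinings, and (J1) gives MSJ. ∎

### Proof of property 2

Both rescalings have MSJ. If they are not disjoint, then by (J2) they are isomorphic. So there is an automorphism $W$ of $(X,\mu)$ with $W\phi_t=\phi_{\kappa t}W$, where $\kappa=b/a$. Replacing $W$ by $W^2$ or $W^{-2}$, we may assume $0<\kappa<1$. As usual, we may take the relation to hold for all $t$ on an invariant set of full measure.

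Let $\lambda$ be the law of $(Wp,\,W\phi_{S_hf(x)}p)$, where $p$ has law $\mu$. W.h.p. $\phi_{S_hf(x)}p=\psi_\beta p$. So by (3.1), the sequence
$$\tilde\rho=|\beta'|\int_0^{1/|\beta'|}(\Phi_t)_*\lambda\,dt$$
is admissible for the short towers.

We have $1/|\beta'|=O(h)$ by (2.2), and $|\beta|h\log h\to0$. By Lemma 3.2(a), the law of $(\phi_up,\phi_u\psi_\beta p)$ converges weakly to $\Delta_0$, uniformly in $0\le u\le1/(\kappa|\beta'|)$. Hence
$$\tilde\rho\to(W\times W)_*\Delta_0=\Delta_0.$$
Lemma 6.1 now gives $k=o_P(h)$ with respect to $\tilde\rho$.

On the other hand, under $\tilde\rho$ we have $q=\phi_tp$ with $t=\kappa h+o_P(h)$. By Lemma 3.1(a), $y=T^nx$ with $n=\kappa h+o_P(h)$. Since $T^h$ maps all but a vanishing fraction of each floor into that floor, w.h.p. $k\in\{n,n-h\}$. As $0<\kappa<1$, this contradicts $k=o_P(h)$. ∎

## 7. Proofs of Theorem A and Corollary C

A minimal component is a subsurface, bounded by saddle connections, in which every half-orbit not ending at a saddle is dense (see e.g. [KKU, Rv]). Fix a minimal component containing a saddle. We represent the flow on it as a special flow covered by Theorem B.

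**The section.** Choose an outgoing separatrix that is dense in the component, and a transverse arc in the interior of the component. Let $I$ be the subarc between the first two intersections of the separatrix with this arc. No forward orbit from the interior of $I$ meets an endpoint of $I$.

In the coordinate $\int\eta$, the first return map to $I$ is a minimal IET $T$, so its permutation is irreducible. Its interior endpoints $\Sigma_0$ are the points that fall into a saddle before returning. The flow is isomorphic to the special flow over $T$ under the return time $f$.

**The roof has type (L).** The function $f$ is bounded away from zero. It is smooth off $\Sigma_0$, up to and including the ends of $I$. On either side of a point $a\in\Sigma_0$, it is a smooth function plus a nonempty finite sum of passage times near saddles.

In Morse coordinates at a saddle, the local Hamiltonian is $uv$. After scaling, a passage time has the form
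$$t_V(x)=\int_x^1V(u,x/u)\,\frac{du}u,$$
where $V>0$ is smooth and $x$ is proportional to the distance from $a$. Put $\mathcal D=x\,d/dx$. For any smooth $V$, as $x\to0$,
$$\mathcal Dt_V=-V(x,1)+t_{v\partial_vV}=-V(x,1)+\int_x^1(\partial_vV)(x/v,v)\,dv\ \longrightarrow\ -V(0,0).$$
Applying this also to $v\partial_vV$ gives $\mathcal D^2t_V\to0$. Hence
$$x^2t_V''=\mathcal D^2t_V-\mathcal Dt_V\to V(0,0)>0.$$
So $f$ has type (L).

**The base is typical.** Let $I_1,\dots,I_d$ be the exchanged intervals. Each endpoint of $I_i$ is joined to a saddle by a piece of separatrix that does not otherwise meet the interior of $I$. Push $I_i$ slightly forward along the flow, and join its ends to the saddles along these separatrices. This gives an integral relative cycle $\gamma_i$ with $\int_{\gamma_i}\eta=|I_i|$.

Let $c_j$ be a first-return orbit starting in the interior of $I_j$, closed up along $I$. It avoids the fixed points, and $\gamma_i\cdot c_j=\pm\delta_{ij}$. So the $\gamma_i$ are linearly independent in $H_1(\mathcal S,\{\eta=0\};\mathbb R)$.

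Thus the length vector of $T$ is the image of the class of $\eta$ under a surjective integral linear map. There are only countably many such maps and permutations. For each of them, the preimage of the exceptional set of Theorem B is null. Outside the union of these preimages, Theorem B applies to every minimal component containing a saddle. This proves Theorem A. ∎

**Proof of Corollary C.** Everything except mild mixing follows from (J2). By Proposition 4.1, $\Delta_0$ is not a weak limit of $\Delta_t$ with $|t|\to\infty$, so the flow is not rigid. Since it has no nontrivial proper factors, it has no nontrivial rigid factor. That is, it is mildly mixing. ∎
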